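\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\dia}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Imag}{Im}

\title{A nearly linear bound for torsion primes of\\ elliptic curves of height at least $d^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $E$ be an elliptic curve over a number field of degree $d$ with a rational point of prime order $p$. It is expected that $p\ll_\eps d^{1+\eps}$. We show that if $d\le p^{1-\eps}$ and $p$ is large, then the height of $j(E)$ is $O_\eps(d^3p^{-1+\eps})$. This proves the expected bound whenever $j(E)$ has height at least $d^2$.
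\end{abstract}

\maketitle

\section{Introduction}

For a positive integer $d$, let $S(d)$ be the set of primes that occur as the order of a rational point on an elliptic curve over a number field of degree $d$. Mazur \cite{Mazur} determined $S(1)$, Kamienny \cite{Kamienny} determined $S(2)$, and Merel \cite{Merel} proved that $S(d)$ is always finite. Another proof of finiteness was recently given by Yap \cite{Yap}. The best published estimate is due to Oesterl\'e \cite[\S6]{DKSS}:
\[
\max S(d)\le (3^{d/2}+1)^2 .
\]
Curves with complex multiplication show that $3d+1\in S(d)$ whenever $3d+1$ is prime \cite{CCS}, and one expects that
\begin{equation}\label{eq:conj}
\max S(d)\ll_\eps d^{1+\eps}.
\end{equation}
Derickx and Stoll \cite{DS} obtain $\max S(d)\le 3d+1$ for large $d$ from conjectures on the analytic ranks of newforms.

Unconditionally, Hindry and Silverman \cite{HS99} proved a bound $O(d\log d)$ for curves with integral $j$-invariant. Their method also gives $p\ll d\,(h(j(E))+\log p)$, where $h$ is the absolute logarithmic Weil height. Thus a counterexample to \eqref{eq:conj} cannot have very small height. Our main result says that it cannot have large height either.

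\begin{theorem}\label{thm:main}
Let $0<\eps<1$, and let $p$ be a prime that is sufficiently large in terms of $\eps$. If an elliptic curve $E$ over a number field of degree $d\le p^{1-\eps}$ has a rational point of order $p$, then
\[
p^2/d\ \ll\ h(j(E))\ \ll_\eps\ d^3p^{-1+\eps}.
\]
\end{theorem}

\begin{corollary}\label{cor:main}
Let $E$ be an elliptic curve over a number field of degree $d$ with a rational point of prime order $p$. If $h(j(E))\ge d^2$, then $p\ll_\eps d^{1+\eps}$. In all cases $p\ll_\eps d^{4/3+\eps}$.
\end{corollary}

The lower bound in Theorem~\ref{thm:main} comes from the method of Hindry and Silverman; the point of the theorem is the upper bound. The closest earlier work is that of Parent \cite{Parent}. He combined the winding quotient with Mumford's repulsion principle \cite{Mumford} to bound by $O(p^5\log p)$ the height of the quadratic points of $X_0(p)$ that do not come from $X_0^+(p)$, assuming Brumer's conjecture.

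We use the same two ingredients, without any hypothesis on the size of the winding quotient. In \S\ref{sec:heights} we show that the sum of the conjugates of a low degree point of $X_1(p)$ has unusually small N\'eron--Tate height. This forces the conjugates to be congruent to one another modulo many primes. To bound these congruences we use sections on $X_1(p)\times X_1(p)$ that vanish to high order on the diagonal, in the spirit of Vojta \cite{Vojta}. The required positivity is proved in \S\ref{sec:curves}. The proof is completed in \S\ref{sec:proof} with an interpolation determinant, a technique due to Laurent \cite{Laurent}.

We do not prove \eqref{eq:conj} in full. The two bounds in Theorem~\ref{thm:main} are compatible when $d$ is larger than about $p^{3/4}$, and our method does not exclude curves whose height lies between them. We also do not treat points of composite order.

\section{Background}\label{sec:background}

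We fix $\eps$ and an auxiliary number $0<\eps'<\eps/3$, and we assume that $p$ is large in terms of both. Implied constants may depend on $\eps$ and $\eps'$. We write $\tau(r)$ and $\sigma(r)$ for the number and the sum of the divisors of $r$.

Let $X/\Q$ be the modular curve that parametrizes pairs $(A,\iota)$, where $A$ is an elliptic curve and $\iota\colon\mu_p\hookrightarrow A$. Sending $(E,P)$ to $E/\langle P\rangle$, with the embedding given by the Weil pairing, identifies $X_1(p)$ with $X$ over $\Q$. The curve $X$ has a smooth model $\cX/\Z$ with geometrically irreducible fibres, which is proper over $\Z[1/p]$; see \cite[\S9.3]{DI}. We call a point \emph{good} if it extends to a point of $\cX$ over the ring of integers of its field of definition. This is a condition only at the places above $p$.

The map $j$ has degree $n=(p^2-1)/2$, and the genus $g$ of $X$ is less than $n$. We put $h(y)=h(j(y))$. The cusps form two reduced divisors $C$ and $C'$ of degree $(p-1)/2$, with $j^*(\infty)=C+pC'$. The cusps in $C$ lie in $\cX(\Z)$, and $q$ is a local parameter along them. Hence a function or pluridifferential whose $q$-expansion has coprime integer coefficients has horizontal divisor on $\cX$. Let $\cL=\mathcal O(j^*(\infty))$. At each place we give a section $f$ of $\cL^k$ the pointwise norm $|f|/\max(1,|j|)^k$.

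The group $G=(\Z/p\Z)^\times/\{\pm1\}$ acts by $\dia a(A,\iota)=(A,a\iota)$. For $p\nmid r$, the correspondence $T_r$ sends $(A,\iota)$ to the sum of its quotients by subgroups of order $r$. These operators preserve good points and satisfy
\begin{equation}\label{eq:hecke}
T_rT_m=\sum_{k\mid(r,m)}k\dia kT_{rm/k^2},\qquad T_r^*=\dia r^{-1}T_r,
\end{equation}
where $*$ denotes the transpose. Indices of Hecke operators are always prime to $p$.

Let $J$ be the Jacobian of $X$. We map a divisor to $J(\Qbar)\otimes\R$ by subtracting a multiple of a cusp. By the Manin--Drinfeld theorem, all cusps map to zero. We write $\langle\cdot,\cdot\rangle$ for the N\'eron--Tate pairing, for which $T_r^*$ is the adjoint of $T_r$.

\begin{proposition}[Kato]\label{prop:kato}
Every system of eigenvalues of the operators $T_r$ and $\dia a$ on $J(\Q)\otimes\C$ belongs to a newform $f\in S_2(\Gamma_1(p))$ with $L(f,1)=0$.
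\end{proposition}
\begin{proof}
By \cite[Cor.\,14.3]{Kato}, a factor $A_f$ of positive rank has $L(A_f,1)=0$. By \cite{Shimura}, all conjugates of $f$ then have vanishing central value.
\end{proof}

An isogeny of degree $r$ changes the Faltings height by at most $\frac12\log r$. By \cite{Silverman}, curves $A$ and $A'$ related by such an isogeny therefore satisfy
\begin{equation}\label{eq:isog}
h(j(A'))\ll h(j(A))+\log 2r .
\end{equation}

\begin{proposition}\label{prop:lower}
Let $(E,P)$ be defined over a number field of degree $d\le p^{1-\eps}$, and let $x$ be the corresponding point of $X$. Then $x$ is good, $E$ does not have complex multiplication, and $h(x)\asymp h(j(E))\gg p^2/d$.
\end{proposition}
\begin{proof}
Choose a field $L$ of degree $O(d)$ over which $P$ is rational and $E$ has good or split multiplicative reduction everywhere. Its ramification indices are less than $p-1$, so $P$ does not lie in the formal group at any place above $p$. Thus $\langle P\rangle$ is \'etale there, and $x$ is good.

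Let $w_v=[L_v:\Q_v]/[L:\Q]$ and $h_E=h(j(E))$. Put $m_v=w_v\log^+|j(E)|_v$ for finite $v$, and $m_v=w_v\max(1,\log|j(E)|_v)$ for infinite $v$. The local N\'eron functions $\lambda_v$ have the following two properties \cite{HS88,HS99,Petsche}.
\begin{itemize}
\item For distinct points $P_1,\dots,P_N$ we have $w_v\sum_{i\ne k}\lambda_v(P_i-P_k)\ge -O(Nm_v)$, with an extra term $-O(w_vN\log N)$ if $v$ is infinite.
\item The group $E(L_v)$ can be divided into $O(1)$ parts such that $w_v\lambda_v(P_1-P_2)\gg m_v$ for distinct $P_1,P_2$ in one part. For finite $v$, the identity component lies in one part.
\end{itemize}
The sum $\sum_vw_v\lambda_v$ vanishes on nonzero torsion points. Applying this to the differences of $\gg p$ multiples of $P$ that lie in one part gives
\begin{equation}\label{eq:mass}
m_v\ll (h_E+\log p)/p
\end{equation}
for each $v$. Using all multiples of $P$ gives the same bound for the sum of $m_v$ over the finite places where $P$ lies on the identity component.

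At an infinite place, \eqref{eq:mass} gives $h_E\gg p/d\ge p^\eps$. The infinite places and the finite places just considered therefore contribute only $O(h_Ed/p)$ to $h_E$. So there is a finite place $v$ at which $P$ has order $p$ in the component group. There $j(E)$ has a pole of order divisible by $p$. Hence $j(E)$ is not integral and $m_v\gg p/d$. Now \eqref{eq:mass} and \eqref{eq:isog} finish the proof.
\end{proof}

Given a non-cuspidal point $x$, let $D$ be the sum of its conjugates and let $H\subseteq G$ be the stabilizer of $D$. Let $N(a,r)$ be the multiplicity of $D$ in $\dia aT_rD$. We control these multiplicities with an argument of Elkies \cite{Elkies}.

\begin{lemma}\label{lem:central}
Let $x$ be a non-cuspidal point of degree at most $p^{1-\eps}$. We may replace $x$ by a point of no larger degree and of comparable height so that the following hold. For each $r$, the function $N(\cdot,r)$ is either zero or the indicator function of one coset of $H$. For $M\ge1$,
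\begin{equation}\label{eq:sparse}
\sum_{r>M,\ N(\cdot,r)\neq0}\tau(r)/r\ \le\ M^{-1/4}p^{o(1)} .
\end{equation}
\end{lemma}
\begin{proof}
Write $x=(A,\iota)$. Consider the group of automorphisms of $\Qbar$ that preserve the prime-to-$p$ isogeny class of $A$. It acts on the $\ell$-isogeny tree for each prime $\ell\ne p$. The orbit of $A$ is finite, so it has a centre, which is a vertex or an edge. Choose this vertex, or the end of this edge that is nearer to $A$. These choices define a cyclic isogeny from $A$ over $\Q(x)$, and we replace $x$ by its image. The degree of the isogeny is polynomially bounded in $[\Q(x):\Q]$ and the height of either curve \cite{GR}. The two heights are therefore comparable, by \eqref{eq:isog} and Proposition~\ref{prop:lower}.

Now every cyclic isogeny of degree $s$ prime to $p$ from $A$ to a conjugate has $s$ squarefree, and its kernel is determined by $s$. These $s$ form a group $\Sigma$ modulo squares, of order at most $p$. The number $N(a,r)$ counts subgroups $K$ of order $r$ with $\dia a(A/K,\iota)\in D$. So $r=sk^2$ with $s\in\Sigma$, and $K$ is determined by $r$. This proves the first claim.

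Take a basis of $\Sigma$ in reduced echelon form. Its pivot primes $\ell_i$ are distinct, and there are $O(\log p)$ of them. Hence $\sum_{s\in\Sigma}s^{-2/3}\le\prod_i(1+\ell_i^{-2/3})=p^{o(1)}$. Since $\tau(r)/r\ll M^{-1/4}r^{-2/3}$ for $r>M$, we obtain \eqref{eq:sparse}.
\end{proof}

From now on $x$ is a point as in Lemma~\ref{lem:central}, $d$ is its degree, and $h=h(x)$. Then $h\gg p^{1+\eps}$. Also $\#H\le d$, because $H$ acts freely on $D$. It remains to prove that $h\ll d^3p^{-1+\eps}$.

\section{N\'eron--Tate heights of low degree points}\label{sec:heights}

\subsection{Local contributions}

For a finite place $v$ and distinct points $y,y'$, let $G_v(y,y')\ge0$ be their intersection number on $\cX$. Thus it is $-\log|z(y)-z(y')|_v$ if both lie in a residue disc with coordinate $z$, and it is zero otherwise.

For infinite $v$, fix a smooth probability measure on the $j$-line supported in $\{1<|j|<2\}$, and let $\nu$ be its pullback to $X(\C)$ divided by $n$. Let $G_v$ be the Green function with singularity $-\log|z-z'|$, curvature $\nu$, and mean zero for $\nu$.

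We fix a local parameter $t_y\in\Qbar(X)$ at each algebraic point $y$. For good $y$ we put
\[
G_v(y,y)=\lim_{y'\to y}\bigl(G_v(y,y')+\log|t_y(y')|_v\bigr).
\]
We extend $G_v$ bilinearly and write $(y\cdot y')$ for the sum of $G_v(y,y')$ over all places, weighted as for the absolute height. Put $e_v=\log p$ for infinite $v$ and $e_v=0$ for finite $v$.

\begin{lemma}\label{lem:discs}
We have $G_v(y,y')\ge-O(e_v/p^2)$ for $y\ne y'$. Each good point $y$ is the centre of a $v$-adic coordinate disc $B_y=\{|z|<1\}$ with the properties below. Here $B_y^-=B_y$ for finite $v$, and $B_y^-=\{|z|\le\frac12\}$ for infinite $v$.
\begin{enumerate}
\item $G_v(y',y'')=-\log|z(y')-z(y'')|_v+O(e_v)$ for $y',y''\in B_y$.
\item $G_v(y',y'')=O(e_v)$ for $y'\in B_y^-$ and $y''\notin B_y$.
\item On $B_y$ the bundle $\cL$ has a generator whose norm has logarithm $O(e_v)$.
\item $B_{\dia by}=\dia bB_y$, and this disc is disjoint from $B_y$ unless $b^6=1$.
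\end{enumerate}
\end{lemma}
\begin{proof}
For finite $v$ take the residue discs. For (4), note that a fixed point of $\dia b$ on a fibre of $\cX$ comes from an automorphism of order $1,2,3,4$ or $6$.

Let $v$ be infinite. Write $\Imag y$ for the imaginary part of the point of the standard fundamental domain below $y$, and let $Y_0=\{\Imag y\le4\}$. We use the heat kernel, as in \cite{JK}. The hyperbolic Green function is $2\pi\int_0^\infty(K_t-1/\mathrm{vol})\,dt$, where $K_t\ge0$ and $\mathrm{vol}\asymp p^2$. It differs from $G_v$ by $1/n$ times a fixed function of $j(y)$ and $j(y')$, hence by $O(1/n)$ on $Y_0\times Y_0$. On this set, Selberg's bound $\lambda_1\ge3/16$ \cite{Selberg} gives $|K_t-1/\mathrm{vol}|\ll e^{-3t/16}$ for $t\ge1$.

Splitting the integral at $t=20\log p$ gives $G_v\ge-O(p^{-2}\log p)$ on $Y_0\times Y_0$. The same bound holds everywhere, because $G_v$ is superharmonic in each variable outside $Y_0$. The injectivity radius on $Y_0$ is $\gg1$, so splitting at $t=1$ gives $G_v=\log^+(1/\mathrm{dist})+O(1)$ on $Y_0\times Y_0$.

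Each component of $\{\Imag y>3/2\}$ is a disc around a cusp of width $w\in\{1,p\}$, with coordinate $t=q^{1/w}$. On it, $G_v(y,y')+\log|t(y)-t(y')|$ is harmonic in each variable, so it is $O(\log p)$ by the maximum principle. The maximum principle also gives $G_v(y,y')=O(1)$ if $\Imag y\ge2$ and $y'$ is outside the disc containing $y$.

If $\Imag y\le3$, take for $B_y$ a hyperbolic disc of small absolute radius. Otherwise take $|t-t(y)|<1/(10p)$. Then (1) and (2) hold, and in (3) we can use the generator $1$ or $j$, respectively. Finally, only elliptic elements of $\mathrm{PSL}_2(\Z)$ have very small displacement on $Y_0$, and $G$ acts freely on the cusps. This gives (4).
\end{proof}

\begin{lemma}\label{lem:pairing}
Let $y$ and $y'$ be good non-cuspidal points of height $O(h)$.
\begin{enumerate}
\item If $y\ne y'$, then $\langle y,y'\rangle\le O(h/p^2)$.
\item In all cases $\langle y,y'\rangle=-(y\cdot y')+O(h/p^2+\log p)$.
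\item If $h(y)=h$, then $(y\cdot y)\le-h/7$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $G_v(j^*(\infty),y)=\log^+|j(y)|_v$, up to $O(1)$ at infinite places. So
\[
(C\cdot y)+p\,(C'\cdot y)=h(y)+O(1).
\]
The function $u=(\eta(p\tau)/\eta(\tau))^{24}$ has divisor $(p-1)(C-C')$ and is bounded on the support of $\nu$. The product formula gives $(\Div u\cdot y)=\int\log|u|\,d\nu\le O(1)$. With the lower bound in Lemma~\ref{lem:discs}, these two relations show that $(C\cdot y)$ and $(C'\cdot y)$ are $O(h/p)$.

Let $\xi$ and $\xi'$ be $C$ and $C'$ divided by their degree. The divisor $y'-\xi$ has degree zero on every fibral component of a regular model that contains $\cX$. Hence, by \cite[\S\S3--5]{Gross},
\[
\langle y,y'\rangle=\langle y-\xi',y'-\xi\rangle=-(y\cdot y')+(y\cdot\xi)+(\xi'\cdot y')-(\xi'\cdot\xi).
\]
Only infinite places contribute to $(\xi'\cdot\xi)$, so it lies between $-O(p^{-2}\log p)$ and $O(\log p)$. This proves (1) and (2).

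The $6$-differential $\Omega=\eta^{24}(dq/q)^6$ has divisor $j^*(\infty)-6(C+C')$. For the coordinate $z$ on $B_y$ we have
\[
\log|\Omega/dz^6|_v(y)\le-\log^+|j(y)|_v+6G_v(C+C',y)+O(e_v).
\]
At finite places this holds because the divisor is horizontal. At infinite places it follows from the description of $B_y$ above. Also $G_v(y,y)=\log|dt_y/dz|_v+O(e_v)$. The product formula for $(\Omega/dt_y^6)(y)$ now gives $6(y\cdot y)\le-h+O(h/p+\log p)$.
\end{proof}

\subsection{Hecke operators that nearly annihilate $J(\Q)$}

Put $\cE=\langle D,D\rangle$. If the conjugates of $x$ were orthogonal, then $\cE$ would be $\gg dh$. We show that it is smaller.

\begin{proposition}\label{prop:small}
We have $\cE\ll d^2h\,p^{-1+\eps'}$.
\end{proposition}
\begin{proof}
Fix an integer $\kappa\ge\max(100,8/\eps')$ and put
\[
Q=\tfrac14p^{1/\kappa},\qquad Y=Q^5,\qquad M=Q^{\eps/3}.
\]
We work with formal sums $T=\sum c_{a,r}\dia aT_r$ with $a\in G/H$ and real coefficients, and we compare them coefficient by coefficient. They act as commuting normal operators on the $H$-invariants of $J(\Q)\otimes\R$. Let $\|T\|$ be the operator norm and let $e(T)=\langle TD,D\rangle$. Then $|e(T)|\le\|T\|\cE$ and $e(T^*)=e(T)$. In all sums below, the terms with $r>p^2$ have total norm $O(p^{-10})$, and we drop them when convenient.

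The divisor $\dia aT_rD-N(a,r)D$ is effective and disjoint from $D$. For $r\le p^2$, Lemma~\ref{lem:pairing}(1) and \eqref{eq:isog} give
\[
e(\dia aT_r)\le b(\dia aT_r):=N(a,r)\,\cE+c_1\sigma(r)d^2h/p^2
\]
for some constant $c_1$. Extend $b$ linearly. For each basis element we have $|e|\le-e+2b$. Hence
\begin{equation}\label{eq:dom}
|e(T')|\le-e(T)+2b(T)\qquad\text{whenever }-T\le T'\le T.
\end{equation}

\emph{Step 1: a positive operator of small norm.} Put
\[
V(u)=\frac1{2\pi i}\int_{(1)}\Gamma(1+s)^2(4\pi^2u)^{-s}\frac{ds}s,\qquad \Phi(u)=\sum_{k\ge1}\frac{V(k^2u)}k .
\]
The number $V(u)$ is the probability that a product of two independent standard exponential variables exceeds $4\pi^2u$. So $V$ decreases from $1$ to $0$, and $V(u)\ll e^{-\sqrt u}$. For $Z>0$ define
\[
I(Z)=\sum_r\frac{\Phi(r/pZ)}r\sum_{m\mid r}\dia m^{-1}T_r,\qquad K(Z)=I(Z)+I(1/Z).
\]
The coefficients of $I(Z)$ are nonnegative and increase with $Z$.

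Let $f=\sum a_rq^r$ be a newform as in Proposition~\ref{prop:kato}, with character $\chi$. The function
\[
\Lambda(s)=(p/4\pi^2)^s\,\Gamma(1+s)^2L(f,1+s)L(\bar f,1+s)
\]
is entire and even, and $\Lambda(0)=0$. Therefore
\[
I_f(Z):=\frac1{2\pi i}\int_{(1)}\Lambda(s)Z^s\frac{ds}s=\sum_{r,m\ge1}\frac{a_r\bar a_m}{rm}V(rm/pZ)
\]
satisfies $I_f(Z)+I_f(1/Z)=0$. By \eqref{eq:hecke}, $I_f(Z)$ agrees with the eigenvalue of $I(Z)$ at $f$, apart from the terms with $p\mid rm$ and the negligible terms of $\Phi$ with $p\mid k$. Since $|a_r|\le\tau(r)\sqrt r$, the difference is $O(p^{-1/3})$ for $Z\le p^{1/10}$. Thus
\begin{equation}\label{eq:K}
\|K(Z)\|\ll p^{-1/3}\qquad(1\le Z\le p^{1/10}).
\end{equation}

\emph{Step 2: multiplication by $T_\ell^*$.} Let $\ell\in[Q,2Q]$ be prime. We have $T_\ell^*T_r=\dia\ell^{-1}T_{\ell r}+\ell\,T_{r/\ell}$, where the last term is absent if $\ell\nmid r$. A divisor of $\ell r$ that does not divide $r$ has the form $\ell m$ with $m\mid r$. It follows that
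\[
T_\ell^*I(Z)=I(Z/\ell)+R_\ell(Z),\qquad
0\le R_\ell(Z)\le\dia\ell^{-1}\bigl(\ell\,I(\ell Z)^{[\ell]}+I(Z/\ell)\bigr),
\]
where $[\ell]$ means that only the terms with $\ell\mid r$ are kept. Put
\[
R_\ell=R_\ell(Y)+R_\ell(1/Y),\qquad U_\ell=I(\ell Y)-I(Y/\ell).
\]
Then $R_\ell-U_\ell=T_\ell^*K(Y)-K(\ell Y)$, so $\|R_\ell-U_\ell\|\ll1/Q$ by \eqref{eq:K}.

\emph{Step 3: bounding $\cE$ in terms of $e(R_\ell)$.} Put $W(u)=\Phi(u/\ell)-\Phi(\ell u)\ge0$. Then
\[
U_\ell=\sum_m\dia m^{-1}B_m,\qquad B_m=\sum_{r:\ m\mid r}\frac{W(r/pY)}rT_r .
\]
The Mellin transform of $W$ is $\zeta(1+2s)\Gamma(1+s)^2(2\pi)^{-2s}(\ell^s-\ell^{-s})/s$. Its only pole in $\operatorname{Re}s>-1$ is a simple pole at $0$. With $\mu$ the M\"obius function,
\[
\sum_{r:\ m\mid r,\ p\nmid r}\frac{a_r}{r^{1+s}}=L(f,1+s)\,(1-a_pp^{-1-s})\,m^{-1-s}\sum_{k\mid m}\mu(k)\chi(k)a_{m/k}k^{-s},
\]
which vanishes at $s=0$. We may therefore move the contour to $\operatorname{Re}s=-\frac12$, where $L(f,1+s)\ll p^{1/2+o(1)}|s|^2$. This gives $\|B_m\|\le p^{o(1)}(Q/Y)^{1/2}$ for $m\le M$, and so
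\begin{equation}\label{eq:B}
\sum_{m\le M}\|B_m\|\ll1/Q .
\end{equation}

Let $U'_\ell=\sum_{m>M}\dia m^{-1}B_m$. Keeping only the terms with $r=m$, we see that
\[
U'_\ell\ge\sum_{r>M}\frac{W(r/pY)}rT_r^* .
\]
On the other hand,
\[
\sum_{m\le M}\mu(m)B_m^*=W(1/pY)+\sum_{r>M}c_r\frac{W(r/pY)}rT_r^*,\qquad|c_r|\le\tau(r).
\]
The terms with $k\asymp\sqrt{pY}$ in the definition of $\Phi$ show that $W(1/pY)\gg1$. So \eqref{eq:dom} and \eqref{eq:B} give $\cE\le p^{o(1)}(-e(U'_\ell)+2b(U'_\ell))$.

Put $\beta=M^{-1/4}\cE+Q^7d^2h/p$. Only indices $r>M$ occur in $U'_\ell$, so $b(U'_\ell)\le p^{o(1)}\beta$ by \eqref{eq:sparse}. By Step 2 and \eqref{eq:B}, $e(U'_\ell)=e(R_\ell)+O(\cE/Q)$. Therefore
\begin{equation}\label{eq:step3}
p^{-o(1)}\cE\le-e(R_\ell)+p^{o(1)}\beta,
\end{equation}
uniformly in $\ell$.

\emph{Step 4: averaging over $\ell$.} Products of $\kappa$ primes in $[Q,2Q]$ are less than $p/2$, so distinct products are distinct in $G$. A coset of $H$ therefore contains $O(d^{1/\kappa})=O(Q^{1-\eps})$ of these primes.

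Call $\ell$ \emph{admissible} if $N((\ell m)^{-1},r)=0$ whenever $m\mid r\le M$. By Lemma~\ref{lem:central} this excludes at most $M^2$ cosets, and hence $O(Q^{1-\eps/3})$ primes. So the sum of $1/\ell$ over admissible $\ell$ is $\gg1/\log p$.

Let $K'=\sum_a\dia a^{-1}K(2QY)$, where $a$ runs over the cosets that contain an admissible prime. An integer $r\le p^2$ has $O(1)$ prime factors in $[Q,2Q]$. Step 2 then shows that
\[
0\le\sum_{\ell\text{ admissible}}R_\ell/\ell\le O(1)\,K'.
\]
By \eqref{eq:K} we have $|e(K')|\ll\cE/Q$. For given $m\mid r$, at most one coset $a$ has $N((am)^{-1},r)\ne0$, and no coset in $K'$ does if $r\le M$. So $b(K')\le p^{o(1)}\beta$ by \eqref{eq:sparse}.

Now sum \eqref{eq:step3} over admissible $\ell$ with weights $1/\ell$, and apply \eqref{eq:dom}. We get $\cE\le p^{o(1)}\beta$. Since $M$ is a fixed positive power of $p$, it follows that $\cE\ll Q^8d^2h/p$.
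\end{proof}

\section{Curves on the square of the modular curve}\label{sec:curves}

In this section we work over $\C$, and we view the points of $X$ as pairs $(A,P)$ with $P$ of order $p$. Let $F_1$ and $F_2$ be the fibre classes on $X\times X$. Let $\Delta_b$ be the graph of $\dia b$, and put $\Delta=\Delta_1$.

Hwang and To \cite{HT} studied the positivity of $t(F_1+F_2)-\Delta$ by means of the injectivity radius. We use Hecke translates of curves instead; compare \cite{BHK}. We need the following result of Freitag and Scanlon \cite{FS}. Suppose that an irreducible plane curve of degree $\delta$ is not horizontal, vertical, or a modular curve $Y_0(r)$. Then it contains at most $(2\delta)^{O(1)}$ points that are isogenous, coordinate by coordinate, to a given point with transcendental coordinates.

\begin{proposition}\label{prop:nef}
For each $b\in G$, the class $p^{1+\eps'}(F_1+F_2)-\Delta_b$ is nef.
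\end{proposition}
\begin{proof}
We may assume $b=1$. Let $Z$ be an irreducible curve other than $\Delta$ or a fibre. Let $\delta_1,\delta_2$ be its degrees over the two factors, and put $\delta=\delta_1+\delta_2$. We must show that $Z\cdot\Delta\le p^{1+o(1)}\delta$.

Let $t$ be the endomorphism of $H^1(X,\Q)$ induced by $Z$, and put $|t|^2=\tr(tt^*)$. Two correspondences have intersection number $\delta_1\delta_2'+\delta_2\delta_1'-\tr(t\,t'^*)$. In particular
\[
Z\cdot\Delta=\delta-\tr t\le\delta+\sqrt{2g}\,|t| .
\]
By adjunction, $|t|^2=2\delta_1\delta_2-Z^2\le\delta^2+2g\delta$. This settles the case $\delta\ge p^2$, so we assume $\delta<p^2$. The image of $Z$ in the $(j,j)$-plane then has degree at most $p^4$.

\emph{Case 1: the image is not a modular curve.} For a prime $\ell\ne p$ put
\[
\Theta_1=T_\ell T_\ell^*-(\ell+1),\qquad\Theta_2=\Theta_1^2-(\ell-1)\Theta_1-\ell(\ell+1).
\]
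These are effective symmetric correspondences, given by cyclic isogenies of degree $\ell^2$ and $\ell^4$. They commute with all endomorphisms of $J_\C$. Indeed, no newform of weight $2$ and prime level has complex multiplication. So endomorphisms only connect newforms that are twists of one another \cite{Ribet}, and such forms have the same $|a_\ell|$.

Call $\ell$ \emph{exceptional} if $\Theta_i\circ Z$ and $Z\circ\Theta_i$ have a common component for some $i$. In that case every point of $Z$ is related to another point of $Z$ by cyclic isogenies of degree $\ell^{2i}$ in both coordinates. If there are $k$ exceptional primes, then a very general point of the image of $Z$ is isogenous to at least $2^k$ points of that image. By \cite{FS} we get $k\ll\log p$. So some prime $\ell\ll(\log p)^2$ is not exceptional.

For this $\ell$ we have $(\Theta_i\circ Z)\cdot(Z\circ\Theta_i)\ge0$. Both curves induce $\Theta_it$, so $|\Theta_it|\le\delta\deg\Theta_i$. Since
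\[
\ell(\ell+1)\,t=(\Theta_1-\ell+1)\,\Theta_1t-\Theta_2t,
\]
we obtain $|t|\ll\ell^4\delta$, which suffices.

\emph{Case 2: the image is $Y_0(r)$.} Here $r\le p^4$. In the coordinates $q^{1/w}$, a branch of $Z$ at a pair of cusps has the form $(z^{e_1},\zeta z^{e_2})$. It meets $\Delta$ with multiplicity at most $e_1$. So the cusps contribute at most $p\delta$ to $Z\cdot\Delta$.

Away from the cusps, the branches of $Z$ are graphs of real M\"obius transformations, and they are transverse to $\Delta$. For a cyclic isogeny $\phi\colon A\to A'$ of degree $r$, let $O_\phi\subset A[p]\times A'[p]$ be the set of pairs $(P,P')$ whose branch belongs to $Z$. Up to signs, it is one orbit of the monodromy group $\Gamma_0(r)$. Its cardinality $o$ satisfies $ro\ll p^2\delta$. We have to count triples $(A,\phi,P)$ with $\phi\in\operatorname{End}(A)\setminus\Z$ of degree $r$ and $(P,P)\in O_\phi$.

By the usual upper bound for class numbers, there are at most $r\,p^{o(1)}$ pairs $(A,\phi)$. At most $r\,p^{-1+o(1)}$ of them have $\phi$ acting as a scalar on $A[p]$, since then $\phi\in\Z+p\operatorname{End}(A)$. It therefore suffices to show that each other pair admits $O(o/p)$ points $P$.

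Suppose $p\nmid r$. The monodromy is $\mathrm{SL}_2(\mathbb F_p)$, acting diagonally through $\phi$. An orbit is given either by $P'=a\phi(P)$ or by a nontrivial value of the Weil pairing of $\phi(P)$ and $P'$. In the first case $o\asymp p^2$, and $P$ must be an eigenvector of $\phi$. In the second case $o\asymp p^3$. The claim holds in both cases.

Suppose $p\mid r$. The monodromy acts on $A[p]$ and $A'[p]$ through the pairs
\[
\begin{pmatrix}a&*\\0&a^{-1}\end{pmatrix},\qquad\begin{pmatrix}a&0\\ *&a^{-1}\end{pmatrix},
\]
with independent off-diagonal entries. If one of the two unipotent groups acts nontrivially on the orbit, it moves one coordinate through $p$ values and fixes the other. Otherwise the orbit consists of the pairs $(aP_0,a^{-1}P_0')$, and only $O(1)$ of these are diagonal. The claim again holds.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

Let $S$ be a set of representatives for $H$ modulo its subgroup of elements of order dividing $6$, and put $s=\#S$. Since $G$ is cyclic, $\#H/6\le s\le d$. By a \emph{translate} we mean one of the $(p-1)/(2\#H)$ pairwise disjoint divisors $\dia aD$. For a translate $D'$, let $\Pi(D')$ be the set of points of $D'\times D'$ that lie on no $\Delta_b$ with $b\in S$.

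For integers $k\le\mu$ we consider sections of $\cL^k\boxtimes\cL^k$, and we write $\|F\|_v$ for the supremum of the norm of $F$ over pairs of good $\C_v$-points. At an infinite place all points count as good. The argument has three parts.
\begin{enumerate}
\item If $F$ vanishes to order $\mu$ along each $\Delta_b$ with $b\in S$, then its leading Taylor coefficients at the points of $\Pi(D')$ are small.
\item By Proposition~\ref{prop:nef}, these Taylor coefficients can be prescribed freely.
\item The product formula for the resulting nonzero determinant bounds $h$.
\end{enumerate}
We begin with (1).

\begin{lemma}\label{lem:local}
Let $D'$ be a translate and let $m\le\mu$. Let $F$ be a section over $\C_v$ with $\|F\|_v\le1$. Suppose that $F$ vanishes to order $\mu$ along each $\Delta_b$ with $b\in S$, and to order $m$ at each point of $D'\times D'$. For $(y,y')\in\Pi(D')$ and $\alpha+\alpha'=m$, let $c$ be the coefficient of $t_y^\alpha t_{y'}^{\alpha'}$ in $F$. Then
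\begin{align*}
\log|c|_v\le{}&k\log^+|j(y)|_v+k\log^+|j(y')|_v-\alpha\,G_v(D',y)-\alpha'G_v(D',y')\\
&-(\mu-m)\sum_{b\in S}G_v(\dia by,y')+O\bigl((\mu s+md)\,e_v\bigr).
\end{align*}
\end{lemma}
\begin{proof}
Suppose first that $y'\in\dia bB_y^-$ for some $b\in S$. By Lemma~\ref{lem:discs} this $b$ is unique, and the other terms of the sum over $S$ are $O(e_v)$. Let $z$ be the coordinate on $B_y$, and let $z'$ be the coordinate on $\dia bB_y$ obtained from it by $\dia b$. Trivialize $\cL$ as in Lemma~\ref{lem:discs}(3). This accounts for the first two terms of the estimate.

Write $F=(z-z')^\mu F_0$. By the maximum principle, $\log|F_0|_v\le O(\mu e_v)$ on the bidisc, where at infinite places we restrict to $|z|,|z'|\le7/8$. Let $f$ be the monic polynomial whose roots are the coordinates of the points of $D'\cap B_y$. Since $\dia bD'=D'$, the same polynomial describes $D'\cap\dia bB_y$.

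For $|\lambda|_v=1$, consider on the curve $f(z')=\lambda f(z)$ the function
\[
\psi=(z-z')^mF_0(z,z')/f(z)^m .
\]
The zeros of $f(z)$ on this curve are points of $D'\times D'$. At each of them the curve is smooth, $f(z)$ is a local parameter, and the numerator vanishes to order $m$. So $\psi$ is analytic.

If $v$ is infinite, there is a radius $\rho\in[3/4,7/8]$ with $|f|\ge e^{-O(d)}$ on the circle $|z|=\rho$. This follows from Chebyshev's bound for the monic polynomial $\prod_i(\rho-|z_i|)$, where the $z_i$ are the roots of $f$. If $v$ is finite, we let $\rho$ tend to $1$. In both cases, the maximum principle on the part of the curve with $|z|,|z'|\le\rho$ gives $\log|\psi(y,y')|_v\le O((\mu+md)e_v)$.

Let $c_{i,i'}$ be the Taylor coefficients of $F$ at $(y,y')$ with respect to $z$ and $z'$. Evaluating all functions at this point, we have
\[
\psi(y,y')=(z-z')^{m-\mu}\sum_{i+i'=m}\frac{c_{i,i'}\,\lambda^{i'}}{f'(z)^if'(z')^{i'}} .
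\]
Since $\lambda$ is arbitrary, the bound holds for each term separately. By Lemma~\ref{lem:discs},
\[
G_v(D',y)=-\log|f'(z)\,dz/dt_y|_v+O(de_v),\qquad G_v(\dia by,y')=-\log|z-z'|_v+O(e_v),
\]
and the first formula has an analogue for $y'$. This proves the estimate.

If there is no such $b$, then all terms of the sum over $S$ are $O(e_v)$. Let $f_1$ and $f_2$ be the polynomials that describe $D'$ in $B_y$ and $B_{y'}$. We apply the same argument to $F/f_1(z)^m$ on the curve $f_2(z')=\lambda f_1(z)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By \S\ref{sec:background} it suffices to bound $h$ from above. Put $\theta=d\,p^{-1+\eps'}$. For a translate $D'$ and $y\in D'$, Galois invariance gives $\langle D',y\rangle=\cE/d$. Proposition~\ref{prop:small} and Lemma~\ref{lem:pairing}(2) then give
\begin{equation}\label{eq:cheap}
(D'\cdot y)=O(\theta h).
\end{equation}
For distinct $b,b'\in S$ we have $(\dia by\cdot\dia{b'}y)=O(\log p)$, by Lemma~\ref{lem:discs}. So Lemma~\ref{lem:pairing}(3) and \eqref{eq:cheap} give
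\begin{equation}\label{eq:nodes}
\sum_{(y,y')\in\Pi(D')}\ \sum_{b\in S}(\dia by\cdot y')
=\sum_{y\in D'}\sum_{b\in S}\Bigl((\dia by\cdot D')-\sum_{b'\in S}(\dia by\cdot\dia{b'}y)\Bigr)\ge\frac{sdh}8 .
\end{equation}

\emph{Parameters.} Let $c_0>0$ be a small constant, chosen below. We fix rational numbers $k/\mu$ and $m_0/\mu$ within a factor $2$ of
\[
\frac{c_0s}d\qquad\text{and}\qquad\min\Bigl(\frac14,\frac{c_0s}{d\theta}\Bigr),
\]
respectively. We let $\mu$ tend to infinity through sufficiently divisible integers, with $p$ and $x$ fixed. Let $\mathcal H=H^0(X,\cL^k)^{\otimes2}$.

\emph{Columns.} The ring $\bigoplus_kH^0(X,\cL^k)$ is a finite module over the subring generated by the sections $1$ and $j$ of $\cL$. Choose homogeneous module generators with integral $q$-expansions. Their products with monomials in $1$ and $j$ give a spanning set of $\mathcal H$. Its elements satisfy $\|F\|_v\le1$ at finite places, and $\|F\|_v$ is bounded independently of $k$ at infinite places.

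\emph{Rows of the first kind.} Multiplication by $\eta^{24k}$ in each variable turns $F\in\mathcal H$ into a modular form. For $b\in S$, let $\sum c_{i,i'}q_1^iq_2^{i'}$ be its expansion at $(\infty,\dia b\infty)$. Consider the functionals
\[
F\longmapsto\sum_{i+i'=a}\binom{i'}mc_{i,i'}\qquad(0\le m<\mu,\quad 0\le a\le3\mu n).
\]
They give the coefficient of $q_1^au^m$ after the substitution $q_2=q_1(1+u)$. If $F$ vanishes to order $m$ along $\Delta_b$, then the coefficient of $u^m$ is a modular form of weight $24k+2m$. Such a form is zero or has fewer than $3\mu n$ zeros. By induction on $m$, the common kernel $\mathcal H_0$ of these functionals is the space of sections that vanish to order $\mu$ along all $\Delta_b$ with $b\in S$.

There are $O(s\mu^2p^2)$ such functionals, and they take integer values on the columns. Cauchy's estimate on $\Imag\tau=p^{-2}$ shows that these values are at most $\exp(O(\mu\log p))$. We keep a maximal linearly independent subset of them.

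\emph{Rows of the second kind.} These are the coefficients of $t_y^\alpha t_{y'}^{\alpha'}$ with $\alpha+\alpha'<m_0$, for all translates $D'$ and all $(y,y')\in\Pi(D')$. We claim that they are linearly independent on $\mathcal H_0$.

Since $d\le p^{1-\eps}$, we have $kn/2>\mu s\,p^{1+\eps'}$. By Proposition~\ref{prop:nef}, the bundle
\[
(\cL^{k/2}\boxtimes\cL^{k/2})\Bigl(-\mu\sum_{b\in S}\Delta_b\Bigr)
\]
is a large multiple of a fixed ample bundle. So it has a section that is nonzero at all the pairs in question. The translates contain at most $dp$ points in total, and $kn/2>m_0dp+2g$. By Riemann--Roch, sections of $\cL^{k/2}$ have arbitrary jets of order less than $m_0$ at all these points. Multiplying the section above by elements of $H^0(\cL^{k/2})^{\otimes2}$ proves the claim.

\emph{The determinant.} Our matrix has independent rows, so it has a nonzero maximal minor. List the rows of the first kind first, and then those of the second kind in order of increasing $\alpha+\alpha'$.

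Fix a place $v$. Lemma~\ref{lem:local} bounds the norm of each row of the second kind on the common kernel of the earlier rows. Note that $F\in\mathcal H_0$ vanishes to order $\mu$ at the points of $D'\times D'$ outside $\Pi(D')$. By the Hahn--Banach theorem, we can subtract a combination of earlier rows so that the same bound holds on all of $\mathcal H\otimes\C_v$. At finite places this is true up to a factor arbitrarily close to $1$. The minor is unchanged.

We now expand the minor and sum over all places. The matrix has $O_p(\mu^2)$ rows, so the number of terms and the norms of the columns contribute $o(\mu^3)$. There are $m_0(m_0+1)/2$ pairs $(\alpha,\alpha')$, and each has $\mu-\alpha-\alpha'\ge\mu/2$. The product formula, \eqref{eq:cheap} and \eqref{eq:nodes} give
\[
\frac{p-1}{2\#H}\cdot\frac{m_0(m_0+1)}2\Bigl(\frac{\mu sdh}{16}-O\bigl(d^2(kh+m_0\theta h+(\mu s+m_0d)\log p)\bigr)\Bigr)\le O(s\mu^3p^2\log p).
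\]
Here $d^2kh$ and $d^2m_0\theta h$ are $O(c_0\mu sdh)$. The terms with $\log p$ on the left are negligible in comparison with $\mu sdh$, because $h\gg p^{1+\eps}$. For $c_0$ small enough, the bracket is therefore at least $\mu sdh/32$, and
\[
h\ll\Bigl(\frac\mu{m_0}\Bigr)^2\,\frac{\#H}d\,p\log p .
\]

If the minimum that defines $m_0/\mu$ equals $1/4$, this gives $h\ll p\log p$, contrary to $h\gg p^{1+\eps}$. Hence $\mu/m_0\ll d\theta/\#H$, and
\[
h\ll d\theta^2p\log p=d^3p^{-1+2\eps'}\log p\ll d^3p^{-1+\eps}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
We may assume that $p$ is large and that $p>d^{1+\eps}$. Then $d\le p^{1-\eps_1}$ with $\eps_1=\eps/(1+\eps)$. Apply Theorem~\ref{thm:main} with a small $\eps_2<\eps_1$ in place of $\eps$. The upper bound gives $h(j(E))\ll d^2p^{\eps_2-\eps_1}$, so $h(j(E))<d^2$ for large $p$. This proves the first statement. Comparing the two bounds gives $p^{3-\eps_2}\ll d^4$, which proves the second.
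\end{proof}

\end{document}
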